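\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\SR}{\mathcal S_{\R}}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\Y}{\mathcal Y}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\Jul}{\mathcal J}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\theenumi}{\alph{enumi}}

\title[Density of hyperbolicity on the real line]{Density of hyperbolicity on the real line\\ for transcendental entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

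\begin{document}

\begin{abstract}
Let $f$ be a real transcendental entire function that has a bounded singular set or is bounded on the real axis. We show that maps which are hyperbolic on the real line are dense in the natural parameter space of $f$. The singular values need not be real or finite in number. This proves a conjecture of Rempe-Gillen and van Strien, and confirms their expectation concerning non-real singular values. The proof combines a new transversality theorem with a theorem of Clark and van Strien on conjugacy classes of interval maps.

By a separate argument, we show that a real transcendental entire function with finitely many singular values, all real, has no invariant line field on its Julia set.
\end{abstract}

\maketitle

\section{Introduction}

Can every one-dimensional dynamical system be approximated by hyperbolic ones without leaving its family? For real quadratic maps the answer is yes, by work of Lyubich \cite{Ly} and of Graczyk and \'Swi\k{a}tek \cite{GS}. Kozlovski, Shen and van Strien \cite{KSS1,KSS2} proved the same for real polynomials and for smooth interval maps.

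Transcendental families were treated by Rempe-Gillen and van Strien \cite{RvS}. They work in the class $\SR$ of real transcendental entire functions whose singular set $S(f)$ is finite and real, and call $f\in\SR$ \emph{real-hyperbolic} if each singular value tends to an attracting cycle or to infinity. They prove that real-hyperbolicity is dense in the parameter space of $f$, provided that $f$ satisfies a \emph{sector condition} near infinity or has \emph{bounded criticality}. They conjecture that this proviso can be dropped. They also expect density of hyperbolicity on the real line when $S(f)\not\subset\R$, a case that their method does not reach. It already occurs for trigonometric polynomials of degree two.

We establish both statements, and also allow infinitely many singular values.

\subsection*{Statement of results}

A quasiconformal homeomorphism of $\C$ is \emph{real} if it commutes with complex conjugation and is increasing on $\R$. The \emph{natural parameter space} $\M_f$ of a real entire function $f$ is the set of pairs $\lambda=(\psi,\phi)$ of real quasiconformal homeomorphisms for which
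\[ g_\lambda:=\psi\circ f\circ\phi^{-1} \]
is entire. Convergence in $\M_f$ means that the maps converge locally uniformly and their complex dilatations converge in $L^\infty$.

\begin{defn}[Hyperbolicity on the real line]
Let $g$ be a real entire function. A point of $\R$ is \emph{settled} if its orbit tends to an attracting cycle or to infinity. We call $g$ \emph{hyperbolic on the real line} if it has finitely many real attracting cycles, and there is a compact, forward-invariant, uniformly expanding set $\Lambda\subset\R$ in which the orbit of every unsettled point lands.
\end{defn}

\begin{thm}[Density of hyperbolicity]\label{thm:main}
Let $f$ be a real transcendental entire function such that $S(f)$ is bounded or $f|_\R$ is bounded. Let $X\subset\R$ be finite. Then, for all $\lambda=(\psi,\phi)$ in an open and dense subset of $\M_f$, the map $g_\lambda$ is hyperbolic on the real line and every point of $\psi(X)$ is settled.
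\end{thm}

By Baire's theorem, all real critical points are settled for a residual set of parameters. When $S(f)$ is finite we can take $X=S(f)\cap\R$, and obtain the following.

\begin{cor}[Finitely many singular values]\label{cor:speiser}
Let $f$ be any real transcendental entire function with finitely many singular values. For $\lambda$ in an open and dense subset of $\M_f$, the map $g_\lambda$ is hyperbolic on the real line and all its real singular values are settled. In particular, such maps are dense among all real trigonometric polynomials of any given degree $n\ge1$.
\end{cor}

\subsection*{Invariant line fields for maps in $\SR$}

In \cite{RvS}, the two geometric hypotheses serve to exclude invariant line fields on the set of points that accumulate on escaping singular orbits. No hypothesis is needed for this.

\begin{thm}[Absence of invariant line fields]\label{thm:nilf}
No function $f\in\SR$ has an invariant line field on its Julia set.
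\end{thm}

\begin{cor}[Density of real-hyperbolicity in families]\label{cor:families}
Let $(f_t)_{t\in N}$ be a continuous family in $\SR$, parametrised by an $n$-dimensional manifold $N$. Suppose that $\#S(f_t)\le n$ for all $t$, and that no two members are conjugate by an increasing real affine map. Then $f_t$ is real-hyperbolic for all $t$ in an open and dense subset of $N$.
\end{cor}

This is the main theorem of \cite{RvS}, their Theorem 1.6, with its third hypothesis removed.

\subsection*{Methods and earlier work}

With non-real singular values, a conjugacy on the real line need not extend to the plane, so the strategy of \cite{RvS} is unavailable. We use instead the theorem of Clark and van Strien \cite{CvS2} that conjugacy classes of real-analytic interval maps are submanifolds of known codimension. It extends work of Avila, Lyubich and de Melo \cite{ALM}. Its authors have announced that it gives density of hyperbolicity in analytic families of interval maps that satisfy a non-triviality condition \cite{CvS2,vS}. Our main task is to show that natural families cannot be trivial. We prove that they are \emph{transversal} to conjugacy classes, however the non-real singular values behave (Theorem~\ref{thm:trans}). The argument descends from Thurston's contraction principle for quadratic differentials \cite{DH,Ep}.

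Theorem~\ref{thm:nilf} is a case of the conjecture that entire functions with finitely many singular values carry no invariant line fields on their Julia sets; see \cite[Section 8.6]{BR}. Rempe \cite{Re} excluded line fields on the escaping set. Dom\'inguez, Makienko and Sienra \cite{DMS} and Astorg \cite{As} excluded them under summability conditions on the singular orbits. Our proof adapts the lifting construction of \cite{Re} to the infinitesimal pullback argument of \cite{ALM}.

We quote \cite{CvS2} as a preprint, and Theorem~\ref{thm:main} depends on it. Theorem~\ref{thm:nilf} and Corollary~\ref{cor:families} do not. Their deep input is contained in \cite{RvS}, which in turn rests on \cite{CvS1}.

\subsection*{Further directions}

We prove nothing about the orbits of non-real singular values; density of hyperbolicity in the complex sense remains open. Nor do we treat functions for which both $S(f)$ and $f|_\R$ are unbounded, or circle maps with singular values off the circle. In these two cases we lack an analogue of the reduction to interval maps in Section~\ref{sec:classes}.

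\section{Preparatory definitions and remarks}

\subsection*{Organisation of the paper}
Section~\ref{sec:linefields} proves Theorem~\ref{thm:nilf} and Corollary~\ref{cor:families}. The later sections do not use it. Section~\ref{sec:parameter} contains the transversality theorem, Section~\ref{sec:classes} adapts the result of \cite{CvS2} to entire functions, and Section~\ref{sec:density} proves Theorem~\ref{thm:main}.

\subsection*{Definitions}
The Julia set of $f$ is denoted by $\Jul(f)$. For a Beltrami differential $\mu$, a quadratic differential $q$ and a vector field $\xi$ we write
\[ f^*\mu=(\mu\circ f)\frac{\overline{f'}}{f'},\quad f^*q=(q\circ f)f'^2,\quad f^*\xi=\frac{\xi\circ f}{f'},\quad \delta_f\xi=\xi\circ f-f'\xi. \]
An invariant line field is a differential $\mu\neq0$ with $f^*\mu=\mu$ and $|\mu|\in\{0,1\}$ almost everywhere. Any of these objects is \emph{real} if it commutes with complex conjugation.

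\subsection*{Quasiconformal vector fields}
A \emph{qc vector field} is a continuous $\xi\colon\C\to\C$ with $\db\xi\in L^\infty$ and $\xi(z)=o(|z|^2)$ at infinity. We use the following standard facts \cite{Ah,GL}. Every $\mu\in L^\infty$ equals $\db\xi$ for some such $\xi$, unique up to adding an affine function. These fields are the velocities at $t=0$ of families of quasiconformal maps with dilatation $t\mu$. If $\xi(x_1)=\xi(x_2)=0$, then
\begin{equation}\label{eq:cauchy}
\xi(x)=-\frac1\pi\int_\C \db\xi(z)\,\frac{(x-x_1)(x-x_2)}{(z-x_1)(z-x_2)(z-x)}\,dA(z).
\end{equation}
A qc vector field is $O(|z|\log|z|)$ at infinity. Locally, it has modulus of continuity $O(t\log(1/t))$ and belongs to $W^{1,2}$. Those with $\|\db\xi\|_\infty\le C$ that vanish at two given points form a compact family.

\begin{lem}[No holomorphic line field near infinity]\label{lem:thurston}
Let $f$ be transcendental entire. Let $q\not\equiv0$ be holomorphic on $\{|z|>R\}$, with $q(z)=O(z^{-3})$. Then no $f$-invariant Beltrami differential agrees with $\bar q/|q|$ almost everywhere on $\{|z|>R\}$.
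\end{lem}

\begin{proof}
Suppose that one does. Increasing $R$, we have $|q(z)|\asymp|z|^{-k}$ for some $k\ge3$. Choose $R'$ larger than $R$ and than $\max_{|z|\le R}|f|$, and let $T$ be a component of $\{|f|>R'\}$. On $T$, the holomorphic function $f^*q/q$ is positive almost everywhere, hence constant. So $|f|^{-k/2}|f'|=O(|z|^{-3/2})$ on $T$.

Put $u=R'^{\,1-k/2}-|f|^{1-k/2}$ on $T$ and $u=0$ elsewhere. Then $u$ is locally Lipschitz and $|\nabla u|=O(|z|^{-3/2})$, so $u$ has a limit at infinity. If the limit is positive, then $|f|>R'$ near infinity, contrary to the Casorati--Weierstrass theorem. If it is zero, then $|f|$ tends to $R'$ at every boundary point of $T$, including $\infty$, contrary to the maximum principle.
\end{proof}

\subsection*{The bounded part of the real dynamics}
If $S(f)\cup\{f(0)\}\subset\{|z|<R\}$, then \cite[Lemma 1]{EL} gives
\begin{equation}\label{eq:EL}
\left|\frac{zf'(z)}{f(z)}\right|\ge\frac1{4\pi}\log\frac{|f(z)|}{R}\qquad\text{whenever }|f(z)|>R.
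\end{equation}

\begin{defn}[Cores]
An interval $J=[a,b]$ with $a<0<b$ is a \emph{core} for $g$ if every real orbit that does not tend to infinity eventually stays in $J$, and each endpoint $e$ is non-critical and of one of two types.
\begin{enumerate}
\item \emph{Incoming}: $e\notin g(J)$, and $g(e)$ lies in the interior of $J$.
\item \emph{Outgoing}: $g$ maps the closed ray beyond $e$ injectively into the open ray beyond an outgoing endpoint $\tau(e)$, with $|g(x)|>2|x|$. Moreover, $g(e)$ is the outermost point of $g(J)$ on that side, and has no other preimage in $J$.
\end{enumerate}
We require $\tau$ to permute the outgoing endpoints.
\end{defn}

An orbit that leaves a core does so beyond an outgoing endpoint, and then tends to infinity.

\begin{lem}[Existence of cores]\label{lem:core}
Let $f$ be as in Theorem~\ref{thm:main}. There are arbitrarily large intervals $J$ which, even after small changes of the endpoints, are cores for $g_\lambda$ for all $\lambda$ near $(\id,\id)$.
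\end{lem}

\begin{proof}
Suppose that $S(f)$ is bounded and $|f|>R$ at some point of a half-axis. By \eqref{eq:EL}, $|f|$ increases from that point outwards, and does so faster than any power of $|x|$. So, in all cases, on each half-axis $f$ is either bounded or tends to $\pm\infty$ in this way.

If $f$ has opposite infinite limits at the two ends, then a large interval $[-b,b]$ is a core with two outgoing endpoints. Otherwise we may assume by symmetry that $f$ is bounded below. Choose a non-critical $a<\inf_\R f$; it will be incoming. If $f(x)\to+\infty$ as $x\to+\infty$, then any large $b$ is outgoing. If not, choose a non-critical $b>\sup_{[a,\infty)}f$. This endpoint is incoming, and $f^2(\R)\subset J$.

These inequalities persist for nearby $g_\lambda$. The conditions on the rays persist because \eqref{eq:EL} holds for $g_\lambda$ with the same $R$.
\end{proof}

We also use classical facts about real-analytic interval maps \cite[Theorems IV.A, IV.B and III.5.1]{dMvS}. They have no wandering intervals and only finitely many non-repelling cycles. A compact invariant set without critical points or non-repelling cycles is uniformly expanding (Ma\~n\'e's theorem). These facts apply to cores, because a core embeds in an interval map (Lemma~\ref{lem:complete}).

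\section{Absence of invariant line fields}\label{sec:linefields}

Let $f\in\SR$. By Lemma~\ref{lem:core}, each singular orbit is bounded or tends to infinity. So the postsingular set is a disjoint union $P=P_B\cup P_I$, where $P_B$ is compact and $P_I$ is a finite union of escaping orbits. Let $L$ be the set of $z\in\Jul(f)$ whose orbits accumulate only on $P_I\cup\{\infty\}$. By \cite[Lemma 6.1 and Theorem 6.2]{RvS}, $\Jul(f)\setminus L$ supports no invariant line field. It remains to deal with $L$.

Fix a repelling cycle $Z$ of period at least two, and put $E=S(f)\cup Z$.

\begin{lem}[Lifting vector fields]\label{lem:lift}
If a qc vector field $\zeta$ vanishes on $E$, then $f^*\zeta$ extends to a qc vector field. It satisfies $\db f^*\zeta=f^*\db\zeta$, and vanishes wherever $\zeta\circ f$ does.
\end{lem}

\begin{proof}
The modulus of continuity and the growth of $\zeta$ show that it has bounded length in the hyperbolic metric of $\C\setminus E$. Since $f$ is a covering over this set, $f^*\zeta$ has bounded length in the hyperbolic metric of $\C\setminus f^{-1}(E)$, and hence in that of $\C\setminus Z$. So $f^*\zeta$ tends to zero at the points of $f^{-1}(E)$, and is $O(|z|\log|z|)$ at infinity. Isolated points are removable for the equation $\db f^*\zeta=f^*\db\zeta$.
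\end{proof}

\begin{lem}[Escaping orbits are separated]\label{lem:sep}
There is $d>0$ such that the discs $\{|z-x|\le d|x|\}$, for large $x\in P_I$, are pairwise disjoint.
\end{lem}

\begin{proof}
Take a large core. All but finitely many points of $P_I$ lie on the rays beyond its outgoing endpoints. The map $f$ permutes these rays, and by \eqref{eq:EL} it increases distances in the coordinate $\log|x|$. All but finitely many points of $P_I$ on the rays are images of other such points.

So two distinct points on one ray can be pulled back, decreasing their logarithmic distance, until one of them belongs to a fixed finite set. As $P_I$ is closed and discrete, their logarithmic distance is bounded below.
\end{proof}

\begin{prop}[Reducing the dilatation near escaping orbits]\label{prop:reduce}
Let $\mu$ be an invariant line field. There are $\theta'<1$ and a qc vector field $\zeta$, vanishing on $P\cup Z$, such that $|\mu-\db\zeta|\le\theta'$ on a neighbourhood of $P_I\cup\{\infty\}$.
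\end{prop}

\begin{proof}
Let $Q$ be the finite-dimensional space of integrable quadratic differentials that are holomorphic on $\C\setminus E$. Let $\theta$ be the norm of $q\mapsto\int\mu q$ on $Q$ with respect to the $L^1$ norm. If $\theta=1$, then $\mu=\bar q/|q|$ for some $q\in Q$, contradicting Lemma~\ref{lem:thurston}. So $\theta<1$.

By the Hahn--Banach theorem, there is $\mu'$ with $\|\mu'\|_\infty\le\theta$ such that $\mu-\mu'$ annihilates $Q$. By \eqref{eq:cauchy}, there is then a qc vector field $\zeta_0$ that vanishes on $E$ and satisfies $\db\zeta_0=\mu-\mu'$.

We improve $\zeta_0$ along $P_I$ by lifting it twice. For large $x\in P_I$ and any vector field $\eta$, \eqref{eq:EL} gives
\begin{equation}\label{eq:gain}
\frac{|f^*\eta(x)|}{|x|}\le C\,\frac{|\eta(f(x))|}{|f(x)|\log|f(x)|}.
\end{equation}
Hence $f^*\zeta_0(x)=O(|x|)$ on $P_I$. Put
\[ \zeta_1=(1-\chi)\zeta_0+\chi f^*\zeta_0,\qquad \chi(z)=\chi_0\bigl(T^{-1}\log\log|z|\bigr), \]
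where $\chi_0$ is a smooth increasing function, equal to $0$ below $1$ and to $1$ above $2$, and $\chi=0$ near the unit disc. Then
\[ \mu-\db\zeta_1=(1-\chi)\mu'+\chi f^*\mu'+(\zeta_0-f^*\zeta_0)\,\db\chi . \]
The last term is $O(1/T)$, since both fields are $O(|z|\log|z|)$. So, for large $T$, the field $\zeta_1$ vanishes on $E$ and $\theta_1:=\|\mu-\db\zeta_1\|_\infty<1$. Also $\zeta_1(x)=O(|x|)$ on $P_I$.

The field $\zeta_2=f^*\zeta_1$ again satisfies $\|\mu-\db\zeta_2\|_\infty\le\theta_1$. By \eqref{eq:gain}, $\zeta_2(x)=o(|x|)$ on $P_I$. Subtract bump functions supported on the discs of Lemma~\ref{lem:sep}, so as to make the field vanish at all large $x\in P_I$. This changes its $\db$-derivative by $o(1)$ at infinity. Then multiply by a cutoff that vanishes on a large disc and equals $1$ near infinity. The resulting field vanishes on $P\cup Z$ and satisfies the required bound near infinity, for any $\theta'\in(\theta_1,1)$.

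Finitely many points $x\in P_I$ remain, and each is isolated in $P\cup Z$. Let $\xi$ be a qc vector field with $\db\xi=\mu$. Using a cutoff in a small disc around $x$, we make our field equal to $\xi-\xi(x)$ near $x$. Then $\mu-\db\zeta=0$ there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nilf}]
Suppose that $\mu$ is an invariant line field supported on $L$. Take $\zeta$ from Proposition~\ref{prop:reduce}, and put $\tilde\mu=\mu-\db\zeta$. Since $P\cup Z$ is forward invariant, Lemma~\ref{lem:lift} can be applied repeatedly. So $(f^n)^*\zeta$ is a qc vector field that vanishes on $f^{-n}(Z)$, and its $\db$-derivative is $\mu-(f^n)^*\tilde\mu$.

A subsequence converges locally uniformly to a qc vector field. The limit vanishes on the backward orbit of $Z$, hence on $\Jul(f)$. As it lies in $W^{1,2}_{\rm loc}$, its $\db$-derivative vanishes almost everywhere on $\Jul(f)$. So, along the subsequence, $(f^n)^*\tilde\mu\to\mu$ in the weak-$*$ topology of $L^\infty(\Jul(f))$.

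On the other hand, $\limsup|(f^n)^*\tilde\mu|\le\theta'$ almost everywhere on $L$. By Fatou's lemma, $|\mu|\le\theta'<1$ on $L$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:families}]
By \cite[Theorem 8.3]{RvS}, an open subset of the parameter space of a map in $\SR$ contains a real-hyperbolic map, provided that none of its members has an invariant line field on $L$. By Theorem~\ref{thm:nilf}, this always holds. The passage from these parameter spaces to the family $(f_t)$, at the end of \cite[Section 8]{RvS}, uses only the two hypotheses that we have kept.
\end{proof}

\section{Parameter spaces and transversality}\label{sec:parameter}

A pair $(\psi,\phi)$ belongs to $\M_f$ if and only if the dilatations satisfy $\mu_\phi=f^*\mu_\psi$. So $\mu_\psi$ and the values of $\psi,\phi$ at $0$ and $1$ are coordinates that make $\M_f$ a real-analytic Banach manifold. The maps $\psi$, $\phi$ and $g_\lambda$ depend analytically on $\lambda$ (compare \cite[Appendix A]{RvS}). Composition identifies $\M_{g_\lambda}$ with $\M_f$, so any parameter may serve as the base point.

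The tangent vectors at the base point are the pairs $(\alpha,\beta)$ of real qc vector fields with $\db\beta=f^*\db\alpha$. The corresponding derivative of $g_\lambda$ is
\[ \alpha\circ f-f'\beta, \]
which we call a \emph{natural vector}.

\subsection*{Perturbations near a core}
Let $J$ be a core for $f$, containing $\nu$ critical points. Let $K$ be the closed $\eps'$-neighbourhood of $J$ in $\C$, where $\eps'$ is so small that $K$ contains no further critical points. Let $\E$ be the Banach space of real functions that are continuous on $K$ and holomorphic in its interior.

The maps $g\in\E$ near $f$ that have, near each critical point $c$, a critical point $c(g)$ of the same order form a submanifold $\Y$. Its tangent space $\E_f$ consists of those $w\in\E$ for which $w-w(c)$ vanishes at each $c$ to at least the order of $f'$. Evaluation at the critical points identifies $\E_f/f'\E$ with $\R^\nu$. The map $\lambda\mapsto g_\lambda|_K$ takes values in $\Y$.

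\begin{defn}[Trivial curves and normal functionals]
Let $\xi$ be a real qc vector field such that $\db\xi$ is $f$-invariant on a neighbourhood of $K$. Let $\psi_t$ be an analytic family of real quasiconformal maps with $\psi_0=\id$, dilatation $t\db\xi$ and velocity $\xi$. We call $\psi_t\circ f\circ\psi_t^{-1}\in\Y$ a \emph{trivial curve}. Its tangent vector is $\delta_f\xi$.

A bounded linear functional on $\E_f$ is \emph{normal} if it vanishes on all these vectors.
\end{defn}

\begin{thm}[Transversality]\label{thm:trans}
Let $\ell$ be a bounded linear functional on $\E_f$, and let $x_0,\kappa\in\R$. Suppose that
\[ \ell(\delta_f\xi)+\kappa\,\xi(x_0)=0\qquad\text{and}\qquad \ell(\alpha\circ f-f'\beta)+\kappa\,\alpha(x_0)=0 \]
for all trivial curves and all natural vectors. Then $\ell$ vanishes on $f'\E$. If $\kappa=0$, then $\ell(w)=\sum_c a_cw(c)$, where $\sum_{f(c)=v}a_c=0$ for every $v$.
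\end{thm}

\begin{proof}
Extend $\eta\mapsto\ell(f'\eta)$ complex-linearly, and define
\[ q(z)=\ell\Bigl(x\mapsto\frac{f'(x)}{z-x}\Bigr),\qquad z\notin K. \]
Taking $\alpha=0$ and $\beta$ affine, we see that $\ell(f')=\ell(xf')=0$. Hence $q(z)=O(z^{-3})$.

Suppose that $q\not\equiv0$, and let $\Delta$ be a disc centred at $0$ with $K$ in its interior. Put $\mu=\bar q/|q|$ outside $\Delta$. If the orbit of $z\in\Delta$ first leaves $\Delta$ at time $n$, put $\mu(z)=(f^n)^*(\bar q/|q|)(z)$. At all other points put $\mu=0$. Then $\mu$ is real, $|\mu|\le1$, and $f^*\mu=\mu$ on $\Delta$.

Choose real qc vector fields with $\db\xi=\mu$ and $\db\beta=f^*\mu$. Then $\xi$ defines a trivial curve, and $(\xi,\beta)$ is tangent to $\M_f$. Subtracting the two hypotheses gives $\ell(f'(\beta-\xi))=0$. Up to an affine function,
\[ (\beta-\xi)(x)=-\frac1\pi\int_{\C\setminus\Delta}(f^*\mu-\mu)(z)\Bigl(\frac1{z-x}-\frac1z-\frac{x}{z^2}\Bigr)dA(z), \]
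and the integral converges uniformly for $x\in K$. Applying the functional, we obtain
\[ \int_{\C\setminus\Delta}q\,f^*\mu=\int_{\C\setminus\Delta}q\,\mu=\int_{\C\setminus\Delta}|q|. \]
As $|f^*\mu|\le1$, this forces $f^*\mu=\bar q/|q|=\mu$ outside $\Delta$. So $\mu$ is invariant on the whole plane, contradicting Lemma~\ref{lem:thurston}.

Thus $q\equiv0$. Its Laurent coefficients are the numbers $\ell(x^jf')$, and polynomials are dense in $\E$. So $\ell$ vanishes on $f'\E$, and therefore $\ell(w)=\sum a_cw(c)$ for some numbers $a_c$. If $\kappa=0$, the second hypothesis now reads $\sum a_c\alpha(f(c))=0$. Since $\alpha$ can be any real smooth field with compact support, the last claim follows.
\end{proof}

In particular, \emph{normal functionals that are linearly independent on $f'\E$ are linearly independent on the tangent space of $\M_f$}. We need two applications of this. For maps with finitely many singular values, results of this kind are known; compare \cite{Ep,As} and \cite[Proposition 7.5]{RvS}.

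\begin{prop}[Critical relations]\label{prop:relations}
Let $v_1,\dots,v_k$ be distinct values of $f$ at critical points in $J$. Suppose that the orbit of $v_i$ stays in $J$ until it first meets a critical point $c_i=f^{n_i}(v_i)$, where $n_i\ge0$. Then the functions $R_i(g)=g^{n_i}(v_i(g))-c_i(g)$ have linearly independent differentials on $\M_f$ at the base point.
\end{prop}

\begin{proof}
Here $v_i(g)$ is the value of $g$ at the continuation of a chosen critical point over $v_i$. Each $R_i$ vanishes along trivial curves, so $dR_i$ is normal. In the direction $f'\eta$, critical values have velocity zero and a critical point $c$ has velocity $-\eta(c)$. Hence
\[ dR_i(f'\eta)=\sum_{j=0}^{n_i}(f^{n_i-j})'(f^j(v_i))\,\eta(f^j(v_i)). \]
Given a non-trivial linear combination, choose an index $i$ occurring in it with $n_i$ maximal. Then $\eta(v_i)$ appears only in the term $j=0$ of $dR_i$, where its coefficient is non-zero. So the combination does not vanish on $f'\E$.
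\end{proof}

\begin{prop}[Perturbing neutral cycles]\label{prop:neutral}
If $f$ has a real cycle of multiplier $\pm1$, then there are $\lambda$ arbitrarily close to the base point for which $g_\lambda$ has a real attracting cycle arbitrarily close to it.
\end{prop}

\begin{proof}
Let $p$ be a point of the cycle and $n$ its period. Let $\ell_0$ and $\ell_1$ be the differentials of $g\mapsto g^n(p)$ and $g\mapsto(g^n)'(p)$. Suppose that $\eta$ has double zeros at the other points of the cycle. Then the derivative of $g^n$ in the direction $f'\eta$ is $(f^n)'\eta+O((x-p)^2)$. So $\ell_0$ and $\ell_1$ are independent on $f'\E$.

Along a trivial curve, the cycle persists with the same multiplier. If this multiplier is $-1$, then the cycle persists under all perturbations. The differential $\ell_1+\frac12(f^n)''(p)\ell_0$ of its multiplier is normal, and hence non-zero on $\M_f$. The claim follows.

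If the multiplier is $1$, write $f^n(x)-x=\gamma(x-p)^j+\cdots$ with $\gamma\ne0$. Along a trivial curve we have $\ell_0=0$ and $\ell_1=-(f^n)''(p)\xi(p)$. So $\ell_0$ is normal, and so is $\ell_1$ if $j\ge3$.

If $j=2$, take a curve in $\M_f$ along which $\ell_0\ne0$. On one side, $p$ splits into two real fixed points of $g^n$, one of them attracting. If $j\ge3$, take a curve with $\ell_0=0$ and $\ell_1=-1$. For small $t>0$, the map $g_t^n$ then has a fixed point $p+O(t)$ with multiplier $1-t+O(t^2)$.
\end{proof}

\section{Conjugacy classes}\label{sec:classes}

Let $I=[-1,1]$, and let $\Omega_\sigma$ be its $\sigma$-neighbourhood in $\C$. Let $\A_\sigma$ be the space of maps $G\colon I\to I$ with the following properties:
\begin{itemize}
\item $G(\partial I)\subset\partial I$, and the cycles in $\partial I$ are repelling;
\item $G$ extends holomorphically to $\Omega_\sigma$ and continuously to its closure;
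\item $G$ has exactly $\nu$ critical points in $\Omega_\sigma$, all in $(-1,1)$ and of prescribed orders.
\end{itemize}
Call a cycle \emph{regular} if its multiplier is not $0$ or $\pm1$. Suppose that all cycles of $F\in\A_\sigma$ are regular. Let $\T_F$ be the set of maps with only regular cycles that are conjugate to $F$ on $I$ by an increasing homeomorphism matching the critical points. Let $d(F)$ be the largest number of critical points in attracting basins whose orbits are infinite and pairwise disjoint.

\begin{thm}[Clark and van Strien {\cite[Theorem A]{CvS2}}]\label{thm:CvS}
Let $F\in\A_\sigma$ have only regular cycles. Then $\T_F\cap\A_\sigma$ is an embedded Banach submanifold of $\A_\sigma$ of codimension $\nu-d(F)$.
\end{thm}

We now transfer what we need from this theorem to a core $J$ of $f$. From here on, \emph{critical orbits} are the orbits of the critical points in $J$, followed up to and including their first point outside $J$. An analytic curve $g_t\in\Y$ with $g_0=f$ is \emph{steady} if, for small $t$, all cycles in $J$ are regular, and the lengths of the critical orbits and the order relations among their points do not depend on $t$.

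\begin{prop}[Functionals that vanish on a conjugacy class]\label{prop:normal}
Suppose that all cycles of $f$ in $J$ are regular, and that no critical orbit meets $\partial J$. Let $s$ be the number of distinct settled values that $f$ takes at critical points in $J$. If $K$ is sufficiently thin, then there is a space $\mathcal N$ of normal functionals, with $\dim\mathcal N\ge\nu-s$, that vanish on the tangent vector of every steady curve.
\end{prop}

\subsection*{Completing a core to an interval map}
At incoming endpoints, the following surgery is that of \cite[Section 3]{RvS}. At outgoing endpoints we push conformal structures forward instead of pulling them back. This keeps the conjugacy conformal near $J$.

\begin{lem}[Completion]\label{lem:complete}
Let $J$ be a core for $f$, and let $K$ be sufficiently thin. For $g\in\Y$ near $f$ there are a map $G_g\in\A_\sigma$ and a real quasiconformal map $h_g$, both depending analytically on $g$, with the following properties.
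\begin{enumerate}
\item $h_g$ is conformal near $J\cup g(J)$, and $G_g\circ h_g=h_g\circ g$ near $J$. Moreover, $h_f$ is conformal near $K\cup f(K)$.
\item $G_g$ has no critical points outside $h_g(J)$. For each outgoing endpoint $e$, an interval outside $h_g(J)$ joins $h_g(e)$ to a regular attracting periodic point. The union of these intervals is mapped injectively into itself, and is attracted to these points.
\item Every other orbit in $(-1,1)$ enters $h_g(J)$ or tends to one of these points.
\end{enumerate}
\end{lem}

\begin{proof}
We first modify $f$ on the real line. We describe what happens beyond $b$; the other side is symmetric. Let $\eps>0$ be small and let $p$ be large. All interpolations below are smooth and have non-vanishing derivative.

Put $\tilde f=f$ up to $b+\eps$. If $b$ is incoming, set $b_1=b+\eps$. If $b$ is outgoing, interpolate on $[b+\eps,b+2\eps]$ to the affine contraction
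\[ B(x)=\operatorname{sgn}(f(b))\cdot\frac{|x|+p}{2}, \]
and use $B$ up to $b_1=p+1$. With $a_1$ defined likewise, $\tilde f$ maps $[a_1,b_1]$ into its interior.

Next, interpolate on $[b_1,b_1+\eps]$ to an affine map $A$. We keep the image of this interval in the interior of $J$ if $b$ is incoming, and in $\{p<|x|<p+1\}$ if $b$ is outgoing. We choose $A$ to send the right endpoint of
\[ \tilde I=[a_1-\eps-1,\ b_1+\eps+1] \]
to an endpoint of $\tilde I$, and we use $A$ beyond $b_1+\eps$. Then $|A'|>1$. Extend $\tilde f$ to a real quasiregular map on a thin rectangle around $\tilde I$. We take it to be holomorphic except over the interpolation intervals, and a local diffeomorphism except over $J$.

Take the width $\eps'$ of $K$ much smaller than $\eps$. For $g$ near $f$, possibly with complex coefficients, we define $\tilde g$ to equal $g$ near $J$ and $\tilde f$ outside $K$. In between, we use fixed smooth cutoffs $\chi$ depending on the real part, and put
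\begin{align*}
\tilde g&=\tilde f+\chi\cdot(g-f)&&\text{at an incoming endpoint},\\
\tilde g^{-1}&=\tilde f^{-1}+\chi\cdot(g^{-1}-f^{-1})&&\text{at an outgoing endpoint}.
\end{align*}

We define a Beltrami coefficient $\mu_g$ in three steps, and put $\mu_g=0$ elsewhere.
\begin{itemize}
\item If $b$ is outgoing, let $\mu_g$ be the dilatation of $\tilde g^{-1}$ on a thin rectangle over $\tilde f([b,b+2\eps])$. Push it forward under the affine contractions. The successive images are disjoint, and lie over $\{|x|<p\}$, beyond $f(J)$.
\item Let $\mu_g$ be the dilatation of $\tilde g$ on a thin rectangle over $[b,b_1+\eps]$ if $b$ is incoming, and over $[b_1,b_1+\eps]$ if $b$ is outgoing. These rectangles are mapped to regions where $\mu_g=0$.
\item On the two half-planes beyond $a_1-\eps$ and $b_1+\eps$, iterate the expanding affine maps until the orbit leaves these half-planes, and pull back.
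\end{itemize}
Then $\mu_g$ is $\tilde g$-invariant on a fixed neighbourhood of $\tilde I$, and depends holomorphically on $g$ as an element of $L^\infty$. It vanishes near $J\cup g(J)$, and $\mu_f$ vanishes near $K\cup f(K)$.

Let $h_g$ solve the Beltrami equation for $\mu_g$ and send the endpoints of $\tilde I$ to $\pm1$. Put $G_g=h_g\circ\tilde g\circ h_g^{-1}$. These maps are holomorphic and uniformly bounded on some $\Omega_{2\sigma}$. They depend holomorphically on $g$ near $h_f(J)$, where $h_g^{-1}$ is conformal. By Vitali's theorem, they do so on all of $\Omega_{2\sigma}$.

The stated properties can now be read off from $\tilde g$. The new cycles are attracting or repelling, and regular, because $G_g$ is quasiconformally conjugate to affine maps near them.
\end{proof}

Write $F=G_f$ and $h=h_f$, and assume the hypotheses of Proposition~\ref{prop:normal}. Then all cycles of $F$ are regular.

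\begin{lem}[Extending infinitesimal conjugacies]\label{lem:extend}
Let $u$ be tangent to $\A_\sigma$ at $F$. Suppose that $u=\delta_F\eta$ near $h(J)$, where $\eta$ is real and holomorphic near $h(J\cup f(J))$. Then $u$ is tangent to an analytic curve in $\T_F\cap\A_{\sigma'}$, for some $\sigma'\le\sigma$.
\end{lem}

\begin{proof}
We extend $\eta$ to a neighbourhood of $I$ as a continuous real solution of
\begin{equation}\label{eq:cohom}
\eta\circ F-F'\eta=u
\end{equation}
with bounded $\db$-derivative. At a non-critical point $x$, this equation determines the germs of $\eta$ at $x$ and at $F(x)$ from each other. Going forward, we first extend $\eta$ along the intervals of Lemma~\ref{lem:complete}(b), up to but excluding their periodic endpoints.

Consider such an endpoint. It has period $n\le2$ and multiplier $\rho>0$. Use a linearising coordinate in which the interval lies on the positive axis. Iterating \eqref{eq:cohom} gives an equation
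\[ \eta(\rho z)-\rho\,\eta(z)=\sum_{j\ge0}u_jz^j, \]
valid in a sector around that axis. This equation has the solution
\[ \eta_0(z)=\sum_{j\ne1}\frac{u_j}{\rho^j-\rho}\,z^j+\frac{u_1}{\rho\log\rho}\,z\log|z| \]
on a full disc. Let $\omega$ be an even cutoff in the angle, supported in the sector and equal to $1$ near $0$. Then
\[ \eta_0+\omega(\arg z)\,(\eta-\eta_0) \]
is a solution on the full disc that agrees with $\eta$ near the positive axis. Its $\db$-derivative is bounded, since $\eta-\eta_0$ is homogeneous under $z\mapsto\rho z$. If $n=2$, transport this solution to the other point of the cycle by \eqref{eq:cohom}.

Going backward, we now extend $\eta$ along all of $(-1,1)$, by Lemma~\ref{lem:complete}(c). The formula above extends it to the cycles in $\partial I$. One more pullback deals with a non-periodic endpoint, if there is one. Since $u(\pm1)=0$, we have $\eta(\pm1)=0$.

After a cutoff away from $I$, the field $\eta$ is a real qc vector field. As $u$ is holomorphic, $\db\eta$ is $F$-invariant near $I$. Let $\psi_t$ have dilatation $t\db\eta$ and fix $\pm1$. Then $\psi_t\circ F\circ\psi_t^{-1}$ is the required curve.
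\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:normal}]
Let $\mathcal N_\sigma$ be the annihilator of the tangent space of $\T_F\cap\A_\sigma$ at $F$. By Theorem~\ref{thm:CvS}, its dimension is $\nu-d(F)\ge\nu-s$. The tangent space of $\A_\sigma$ is defined by finitely many linear conditions on jets, so its polynomial elements are dense in it. Hence, for $\sigma'<\sigma$, restriction from $\mathcal N_{\sigma'}$ to $\mathcal N_\sigma$ is injective. It is bijective because the dimensions agree. So $\mathcal N_\sigma$ annihilates every vector $u$ as in Lemma~\ref{lem:extend}.

Let $D$ be the derivative of $g\mapsto G_g$ at $f$, and put
\[ \mathcal N=\{\ell\circ D:\ell\in\mathcal N_\sigma\}. \]
Suppose that $\ell\circ D=0$, and let $v$ be a polynomial tangent to $\A_\sigma$. By Lemma~\ref{lem:complete}(a), the function $w=(v\circ h)/(h'\circ f)$ belongs to $\E_f$. Differentiating $G_g\circ h_g=h_g\circ g$ in the direction $w$ gives
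\[ Dw-v=\delta_F\eta\quad\text{near }h(J),\qquad\text{where }\eta=\dot h\circ h^{-1}. \]
By Lemma~\ref{lem:extend}, $\ell(v)=\ell(Dw)=0$. Hence $\ell=0$, and $\dim\mathcal N\ge\nu-s$.

Now let $g_t$ be steady. All cycles of $G_{g_t}$ are regular, so they move continuously and none is created. An orbit leaving the core lands in a fundamental domain for the injective dynamics of Lemma~\ref{lem:complete}(b). So the order of the full critical orbits of $G_{g_t}$ is independent of $t$. The same holds for their order relative to the attracting cycles, since landing on a cycle is a coincidence between two points of a critical orbit.

Real-analytic interval maps with only hyperbolic cycles that share these combinatorial data are topologically conjugate; see \cite[Theorem II.3.1]{dMvS} and \cite[Lemma 3.5]{RvS}. Thus $G_{g_t}\in\T_F$, and $\mathcal N$ annihilates the tangent vector of $g_t$.

Finally, trivial curves are steady, because no critical orbit meets $\partial J$ and quasiconformal conjugacies preserve regularity of cycles. So the elements of $\mathcal N$ are normal.
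\end{proof}

\section{Density of hyperbolicity}\label{sec:density}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $U\subset\M_f$ be open and non-empty. We shall shrink $U$ several times, keeping it connected, until all its elements have the required properties. By Lemma~\ref{lem:core}, we may assume that one interval $J$ is a core for all $g_\lambda$ with $\lambda\in U$, and contains $\psi(X)$. Let $\nu$ be the number of critical points in $J$, and $r$ the number of their distinct critical values. Both are constant on $U$.

\smallskip\noindent\emph{Step 1: Removing neutral cycles.}
The set of $\lambda\in U$ with no real attracting cycle of period greater than $N$ is closed, and these sets cover $U$. By Baire's theorem, one of them has interior, and we replace $U$ by an open subset of it. The number of real cycles of period at most $N$ is locally bounded, and attracting cycles persist. So we may assume that the number of real attracting cycles is constant on $U$. By Proposition~\ref{prop:neutral}, no map in $U$ has a real neutral cycle.

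\smallskip\noindent\emph{Step 2: Fixing the settled critical orbits.}
Being settled is an open condition. So we may assume that the same $s$ critical values are settled throughout $U$, and that the other $m=r-s$ are settled nowhere in $U$. We call the latter \emph{free}. Their orbits stay in $J$ and avoid $\partial J$.

By Baire's theorem, there is a parameter at which every relation $g^i(c)=g^j(c')$ between critical points of $J$ either fails or holds on all of $U$. By Proposition~\ref{prop:relations}, this parameter has no periodic real critical point. Move the endpoints of $J$ slightly off its critical orbits.

Each attracted critical orbit either lands on its cycle throughout $U$, or is represented by one point in a fundamental domain of that cycle. So the order of the settled critical orbits is governed by persistent equalities and finitely many strict inequalities. Shrinking $U$ around our parameter, we may assume the following throughout $U$:
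\begin{itemize}
\item all real cycles are regular;
\item no critical orbit meets $\partial J$;
\item the lengths and the order of the settled critical orbits are constant.
\end{itemize}

\smallskip\noindent\emph{Step 3: There are no free values.}
Suppose that $m>0$. Choose a parameter in $U$ that maximises the number $k$ of free values whose orbit contains a critical point. Make it the base point, and call its map $f$. Then $k<m$, since otherwise some critical point with a free value would be periodic.

By Proposition~\ref{prop:relations}, the $k$ relations define a connected analytic submanifold $M\subset U$ of codimension $k$ through the base point. We take $M$ small.

\smallskip\noindent\emph{Claim. Every analytic curve in $M$ through the base point is steady.}

Consider itineraries with respect to the critical points in $J$. By maximality of $k$, the remaining $m-k$ free values never meet a critical point on $M$, so their itineraries are constant. Each of the other $k$ values follows a fixed finite itinerary to a critical point, and then continues as another free value. This process ends at one of the $m-k$ values. So all points on free critical orbits have constant itineraries on $M$.

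Suppose that two such points $x,y$ coincide at one parameter of $M$ but not at another. They have the same itinerary throughout $M$, and so each iterate is injective on $[x,y]$ until the itinerary reaches a critical point. If it did reach one, then $x=y$ throughout $M$. So it does not.

As there are no wandering intervals, the itinerary is eventually periodic, say of period $n$. The map $g^{2n}$ is increasing on the interval of points with this periodic itinerary. Each such point is therefore fixed by $g^{2n}$ or tends to an attracting cycle. So there is $i$ such that $g^i(x)$ and $g^i(y)$ are fixed by $g^{2n}$ at every parameter in $M$. Hyperbolic fixed points cannot merge, which is a contradiction.

Thus coincidences between free critical orbits are constant on $M$. A free orbit never meets a settled one. By Step 2 and continuity, all order relations are constant. This proves the Claim.

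\smallskip
Let $\mathcal N$ be given by Proposition~\ref{prop:normal}. By Theorem~\ref{thm:trans}, the elements of $\mathcal N$ that vanish on all natural vectors form a space of dimension at most $\nu-r$. So $\mathcal N$ induces a space of functionals on the tangent space of $\M_f$ of dimension at least
\[ (\nu-s)-(\nu-r)=m. \]
By the Claim, they all vanish on the tangent space of $M$. This has codimension $k<m$, a contradiction. Hence $m=0$.

\smallskip\noindent\emph{Step 4: Hyperbolicity.}
For $\lambda\in U$, let $\Lambda_\lambda$ be the set of unsettled points of $J$. It is compact and forward invariant, and contains no critical points and only repelling cycles. By Ma\~n\'e's theorem it is uniformly expanding. Every unsettled real orbit lands in it, so $g_\lambda$ is hyperbolic on the real line.

\smallskip\noindent\emph{Step 5: The marked points.}
It remains to show that no $x_0\in X$ has $\psi(x_0)\in\Lambda_\lambda$ for all $\lambda$ in an open subset of $U$. Suppose otherwise. Move the base point into that subset, and write $f$, $\Lambda$ and $x_0$ for the corresponding map, set and point.

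By structural stability of expanding sets, there are conjugacies $H_\lambda\colon\Lambda\to\Lambda_\lambda$ that depend analytically on $\lambda$ at each point. The set $\Lambda$ contains no interval, since such an interval would be expanded injectively for ever. So $\psi(x_0)=H_\lambda(x_0)$ for $\lambda$ near the base point. Define
\[ \ell(w)=\sum_{j\ge0}\frac{w(f^j(x_0))}{(f^{j+1})'(x_0)}. \]
Differentiating $H_\lambda\circ f=g_\lambda\circ H_\lambda$ gives $\ell(\alpha\circ f-f'\beta)+\alpha(x_0)=0$ for all natural vectors. Also $\ell(\delta_f\xi)+\xi(x_0)=0$ for all trivial curves, because the sum telescopes.

By Theorem~\ref{thm:trans}, $\ell(f'\eta)=0$ for all real polynomials $\eta$. So the finite signed measure that places the mass $1/(f^j)'(x_0)$ at $f^j(x_0)$, for each $j\ge0$, is zero. But its total mass at $x_0$ is $1$ if $x_0$ is not periodic, and $(1-1/\rho)^{-1}$ if $x_0$ is periodic with multiplier $\rho$. This is a contradiction.

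Since $X$ is finite and being settled is an open condition, all points of $\psi(X)$ are settled on some open subset of $U$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:speiser}]
The real singular values of $g_\lambda$ are the points of $\psi(S(f)\cap\R)$, so the first claim follows from Theorem~\ref{thm:main}.

A trigonometric polynomial $f$ has finitely many singular values. For $\lambda$ near the base point, $g_\lambda$ is linearly conjugate to a real trigonometric polynomial of the same degree, whose coefficients tend to those of $f$ as $\lambda$ tends to the base point \cite[Lemma 2.7 and the proof of Corollary 1.3]{RvS}. This gives the second claim.
\end{proof}

\end{document}
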